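\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbf{E}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\DD}{\mathbf{D}}
\newcommand{\dif}{\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\wT}{\widehat{T}}
\newcommand{\wY}{\widehat{Y}}
\newcommand{\wH}{\widetilde{H}}
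\newcommand{\av}[1]{\langle #1\rangle}

\title{Large charge fluctuations of i.i.d. matrices are universal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that bulk universality for complex non-Hermitian i.i.d. matrices holds with a \emph{relative} error. Suppose that the entries have a smooth density or a small Gaussian component. Then every event concerning the eigenvalues in a bulk disk of radius $N^{-1/2+c}$ has the same probability as in the Ginibre ensemble, up to a factor $1+O(N^{-c})$ and an additive error $O(\ee^{-N^c})$. On polynomially large scales this gives the Jancovici--Lebowitz--Manificat law for the number of eigenvalues in a disk, in all three regimes and with the sharp constants, as well as the exact asymptotics of the hole probability. The main new tool is a local limit theorem for the triangular matrix that the Arnoldi algorithm produces from the resolvent.
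\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be an $N\times N$ matrix with independent, identically distributed (i.i.d.) centered complex entries of variance $1/N$. Its eigenvalues $\sigma_i$ fill the unit disk with density $N/\pi$. For a point $z$ in the bulk, the count
\begin{equation}\label{eq:count}
\cN_R:=\#\big\{i:\ |\sigma_i-z|<R/\sqrt N\big\}
\end{equation}
is therefore close to $R^2$ when $R$ is large. For Gaussian entries, that is, for the \emph{Ginibre ensemble}, the eigenvalues form a two-dimensional Coulomb gas, and $\cN_R-R^2$ is the net charge of a disk. Jancovici, Lebowitz and Manificat \cite{JLM} predicted that in such a gas
\begin{equation}\label{eq:JLM}
\P\big(|\cN_R-R^2|\ge R^\alpha\big)=\exp\big(-R^{\varphi(\alpha)+o(1)}\big),\qquad
\varphi(\alpha)=\begin{cases}2\alpha-1,&1/2<\alpha\le1,\\ 3\alpha-2,&1\le\alpha\le2,\\ 2\alpha,&\alpha\ge2.\end{cases}
\end{equation}
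The first line is the Gaussian tail of a variable whose variance is of order $R$. This perimeter growth of the variance is the strongest form of \emph{hyperuniformity}. The second line is the cost of moving charge across a boundary layer, and the third is the cost of rearranging the whole disk.

For non-Gaussian entries the eigenvalues have no explicit density, and there is no electrostatic energy from which \eqref{eq:JLM} could be read off. Do they still obey this law? We show that they do on polynomially large scales, as a consequence of a much stronger statement.

\begin{theorem}[Informal statement]
Let the entries of $X$ have a smooth density or a small Gaussian component. There is $c>0$ such that every event $\cE$ concerning the eigenvalues within distance $N^{-1/2+c}$ of a bulk point satisfies
\begin{equation}\label{eq:informal}
\P(\cE)=\big(1+O(N^{-c})\big)\,\P_{\mathrm{Ginibre}}(\cE)+O\big(\ee^{-N^c}\big).
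\end{equation}
In particular, \eqref{eq:JLM} holds for $R$ up to a power of $N$, with the Ginibre constants.
\end{theorem}

The precise statements are Theorem~\ref{thm:iid} and Corollary~\ref{cor:JLM}. Theorem~\ref{thm:def} proves \eqref{eq:informal} for an arbitrary deterministic matrix perturbed by Gaussian noise.

For the Ginibre ensemble, \eqref{eq:JLM} is known in detail \cite{JLM,Shirai,FL} thanks to Kostlan's description of the moduli of the eigenvalues \cite{Kostlan}. Nazarov, Sodin and Volberg \cite{NSV} proved it for the zeros of the Gaussian entire function. For general i.i.d. matrices, even hyperuniformity is recent. Cipolloni, Erd\H{o}s and Kolupaiev \cite{CEK} proved $\mathrm{Var}(\cN_R)\le R^{2-1/20+o(1)}$ on all mesoscopic and macroscopic scales, and they conjectured perimeter growth. Their work follows the theorem of Lebl\'e \cite{Leble} for the Coulomb gas. Lachi\`eze-Rey \cite{LR} obtained the bound $R^{1+o(1)}$ on small mesoscopic scales, after averaging over the center of the disk.

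Bulk universality was proved by Tao and Vu \cite{TV} under four matching moments, and in general by Maltsev and Osman \cite{MO}; see \cite{DY,Osman} for real matrices. These theorems concern correlation functions of fixed order in windows of bounded size $R$. The local circular law \cite{BYY} covers growing windows, but it does not identify the size of the probabilities in \eqref{eq:JLM}. Large deviations of the spectral radius were studied by Han \cite{Han}. We are not aware of an earlier result that determines the probabilities in \eqref{eq:JLM} for non-Gaussian entries and polynomially large $R$. The relation between \eqref{eq:informal} and ordinary universality is that between Cram\'er's theorem and the central limit theorem.

Correlation functions are a poor tool for this problem. The probability that a disk is empty is about $\ee^{-R^4/4}$, and it is an alternating sum of their integrals. A polynomially small error in the terms destroys the sum. We use a different set of coordinates instead. Put $Y=X-z$, choose a random unit vector $v_0$, and let $v_1,\dots,v_m$ be the Gram--Schmidt orthonormalization of $Y^{-1}v_0,\dots,Y^{-m}v_0$, where $m$ is a small power of $N$. Then
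\begin{equation}\label{eq:arn}
Yv_j=\sum_{i=1}^jT_{ij}v_{i-1},\qquad 1\le j\le m,
\end{equation}
for an upper triangular matrix $T$. This is a form of the shift-and-invert Arnoldi algorithm of numerical linear algebra \cite{Ruhe}. Two properties make $T$ useful here.

First, $T$ determines the eigenvalues near $z$ up to an error $\ee^{-N^c}$. This accuracy is needed, because eigenvalues are badly conditioned with a probability that is only polynomially small. Second, if $X$ has a Gaussian component, then the density of $T$ is an integral of a \emph{positive} function. The Jacobian in this integral is $|\det Y|^{2m}$, which involves only the single point $z$. No cancellation occurs, so we can evaluate the integral with a relative error. We find that the entries of $T$ are asymptotically independent and have universal distributions.

Several ingredients come from earlier work. Krylov reductions of Gaussian matrices are classical \cite{DE}. Maltsev and Osman \cite{MO} analyzed their partial Schur decomposition by a Gaussian approximation of spherical integrals and a duality formula for determinants, and we use both devices. The Gaussian component is removed by the reverse heat flow of \cite{EPRSY}.

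\subsection*{Notations and conventions}
For an $N\times N$ matrix $K$ we write $\av{K}=N^{-1}\mathrm{Tr}\,K$. The operator and Hilbert--Schmidt norms are $\|K\|$ and $\|K\|_2$. The open disk of radius $r$ around the origin is $\DD(r)$. A standard complex Gaussian variable has density $\pi^{-1}\ee^{-|w|^2}$. The \emph{Ginibre matrix} $G$ has independent standard complex Gaussian entries divided by $\sqrt N$. We denote by $\gamma_1,\gamma_2,\dots$ independent variables, where $\gamma_k$ has density $x^{k-1}\ee^{-x}/(k-1)!$ on $(0,\infty)$. All statements are for sufficiently large $N$.

An identity of the form \eqref{eq:informal} that holds uniformly over all events also holds for expectations of functions with values in $[0,1]$, by integration over level sets. We use this without further comment.

\section{Main results}

Let the entries of $X$ be independent copies of $N^{-1/2}\chi$. We make the following assumption, in which $\kappa_0>0$ is a small absolute constant.

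\begin{assumption}\label{ass}
The complex random variable $\chi$ satisfies
\begin{equation}\label{eq:mom}
\E\chi=\E\chi^2=0,\qquad \E|\chi|^2=1,\qquad \E\exp(|\chi|^2/C_0)\le2
\end{equation}
for a constant $C_0$. In addition, one of the following holds.
\begin{enumerate}
\item[(a)] We have $\chi=\sqrt{1-t}\,\chi_0+\sqrt t\,g$ with $t=N^{-\kappa_0}$. Here $\chi_0$ may depend on $N$ and satisfies \eqref{eq:mom}, and $g$ is an independent standard complex Gaussian.
\item[(b)] The variable $\chi$ has a positive smooth density $p$ on $\C$, independent of $N$, and every derivative of $\log p$ grows at most polynomially.
\end{enumerate}
\end{assumption}

Condition (a) includes every sub-Gaussian law as in \eqref{eq:mom} that has a larger Gaussian component, since the excess can be absorbed into $\chi_0$. No moment matching beyond the second order is assumed.

For $z\in\C$ and $a>0$ let $\xi_{z,a}$ be the point process $\{\sqrt{Na}\,(\sigma_i-z)\}_{i\le N}$. Let $\xi^{\mathrm{Gin}}$ be the process $\xi_{0,1}$ for the matrix $G$. An \emph{event in $\DD(r)$} is a Borel set of point configurations that depends only on the points in $\DD(r)$.

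\begin{theorem}[Universality with relative error]\label{thm:iid}
Let $X$ satisfy Assumption~\ref{ass} and fix $\delta>0$. There is $c>0$ such that, uniformly in $|z|\le1-\delta$ and in all events $\cE$ in $\DD(N^c)$,
\begin{equation}\label{eq:main}
\P(\xi_{z,1}\in\cE)=\big(1+O(N^{-c})\big)\,\P(\xi^{\mathrm{Gin}}\in\cE)+O\big(\ee^{-N^c}\big).
\end{equation}
\end{theorem}

Recall $\cN_R$ from \eqref{eq:count}, and put $\cK_R:=\#\{k\ge1:\gamma_k<R^2\}$.

\begin{corollary}[Jancovici--Lebowitz--Manificat law]\label{cor:JLM}
In the setting of Theorem~\ref{thm:iid} the following statements hold.
\begin{enumerate}
\item[(i)] Uniformly in $1\le R\le N^{c/5}$ and in integers $0\le n\le N^{2c/5}$,
\[
\P(\cN_R=n)=\big(1+O(N^{-c})\big)\,\P(\cK_R=n).
\]
\item[(ii)] In particular, if $R\to\infty$ with $R\le N^{c/5}$, then
\[
\P(\cN_R=0)=\big(1+O(N^{-c})\big)\prod_{k\ge1}\P(\gamma_k\ge R^2)=\exp\big(-(\tfrac14+o(1))R^4\big).
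\]
\item[(iii)] Fix $\alpha>1/2$ and $b>0$, and let $R\to\infty$ with $R\le N^{c/(5\alpha)}$. Then the probabilities $\P(|\cN_R-R^2|\ge bR^\alpha)$ and $\P(|\cK_R-R^2|\ge bR^\alpha)$ have ratio $1+O(N^{-c})$. Moreover,
\[
-\log\P\big(|\cN_R-R^2|\ge bR^\alpha\big)=(1+o(1))\begin{cases}
\frac{\sqrt\pi}{2}\,b^2R^{2\alpha-1},&1/2<\alpha<1,\\[2pt]
\frac16\,b^3R^{3\alpha-2},&1<\alpha<2,\\[2pt]
\frac{\alpha-2}{2}\,b^2R^{2\alpha}\log R,&\alpha>2.\end{cases}
\]
\end{enumerate}
\end{corollary}

We deduce Theorem~\ref{thm:iid} from a result in which the non-Gaussian part is arbitrary. Let $A$ be a deterministic $N\times N$ matrix, $t\in(0,1]$ and $z\in\C$. Put $B:=A-z$, and suppose that there is $\eta>0$ with
\begin{equation}\label{eq:eta}
t\av{H}=1,\qquad\text{where}\quad H:=(B^*B+\eta^2)^{-1},\quad \wH:=(BB^*+\eta^2)^{-1}.
\end{equation}
Such an $\eta$ is unique. Define
\begin{equation}\label{eq:a}
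a:=\eta^2\av{H\wH}+\frac{|\av{BH^2}|^2}{\av{H^2}}.
\end{equation}
The quantity $Na/\pi$ is the local density of eigenvalues that appears in \cite{MO}.

\begin{theorem}[Arbitrary deformations]\label{thm:def}
There are absolute constants $\kappa,c>0$ with the following property. Let $X=A+\sqrt t\,G$, and assume that
\begin{equation}\label{eq:hyp}
\|B\|+t^{-1}+\eta^{-1}\le N^\kappa,\qquad |a_*-a|\le N^{-1/6}.
\end{equation}
Then \eqref{eq:main} holds with $\xi_{z,a_*}$ in place of $\xi_{z,1}$, uniformly in $A,t,z,a_*$ and in all events $\cE$ in $\DD(N^c)$.
\end{theorem}

\begin{remark}
We comment on the scope of these results.

\smallskip
\emph{(i) [Fluctuations].} Counts are bounded by $N$, so the additive error in \eqref{eq:main} is negligible for moments. Thus the number variance of a set in the window agrees with its Ginibre value up to a factor $1+O(N^{-c})$ and a super-polynomially small error. For disks this value is $(1+o(1))R/\sqrt\pi$.

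\smallskip
\emph{(ii) [Largest hole].} Apply Corollary~\ref{cor:JLM}(ii) and a union bound over a grid of mesh $N^{-1/2}$. For every fixed $\epsilon>0$, with probability tending to one, every disk with center in $\DD(1-\delta)$ and radius $(1+\epsilon)(4\log N)^{1/4}N^{-1/2}$ contains an eigenvalue. The largest gap of the Ginibre ensemble has this size, with the same constant \cite{LO}.

\smallskip
\emph{(iii) [What is not proved].} The exponent $c$ is small, and we have not optimized it. The identity \eqref{eq:main} cannot hold on macroscopic windows, where the fluctuations depend on the fourth cumulant of $\chi$ \cite{CES23}. We expect \eqref{eq:JLM} to remain true there, but we do not prove it. Real entries and discrete entries are not covered.
\end{remark}

\section{Proof strategy}\label{sec:strategy}

Until the end of Section~\ref{sec:zeros} we work in the setting of Theorem~\ref{thm:def}, with
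\[
Y:=X-z=B+\sqrt t\,G,\qquad m:=\lfloor N^\kappa\rfloor,\qquad \lambda:=N/t.
\]
The letter $C$ denotes absolute constants that do not depend on $\kappa$. We take $\kappa$ so small that $m^C\le N^{1/100}$ for each of the finitely many values of $C$ that occur. By \eqref{eq:eta} we have $\eta^2\le t\le1$. By \eqref{eq:hyp}, the eigenvalues of $H$ and $\wH$ and the numbers $t,\eta,a,a_*$ all lie in $[m^{-C},m^C]$.

Let $v_0$ be uniform on the unit sphere of $\C^N$ and independent of $G$. Put $u_j:=Y^{-j}v_0$. Almost surely $u_0,\dots,u_m$ are linearly independent. Let $v_1,\dots,v_m$ be the Gram--Schmidt orthonormalization of $u_1,\dots,u_m$. The vector $v_0$ is not included in this orthonormalization. Since $Yu_j=u_{j-1}$, there is a unique upper triangular $m\times m$ matrix $T$ satisfying \eqref{eq:arn}, and its diagonal is positive. We call $T$ the \emph{Arnoldi matrix} and rescale it by
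\begin{equation}\label{eq:That}
\wT_{1j}:=\frac{\sqrt N\eta}{t}\,T_{1j},\qquad \wT_{ij}:=\sqrt{Na_*}\,T_{ij}\quad(i\ge2).
\end{equation}

Let $\sT$ be the upper triangular $m\times m$ matrix with independent entries, where $\sT_{jj}=\sqrt{\gamma_j}$ and $\sT_{ij}$ is a standard complex Gaussian for $i<j$. Its density is proportional to $\prod_j\sT_{jj}^{2j-1}\exp(-\|\sT\|_2^2)$. Our main technical result is the following.

\begin{proposition}[Local limit theorem]\label{prop:llt}
Uniformly over Borel sets $\mathcal F$ of triangular matrices,
\[
\P(\wT\in\mathcal F)=\big(1+O(N^{-1/7})\big)\,\P(\sT\in\mathcal F)+O(\ee^{-m}).
\]
\end{proposition}

The next statement says that the local eigenvalues can be recovered from $\wT$ by a rule that does not depend on the model.

\begin{proposition}[Reconstruction]\label{prop:rec}
For every event $\cE$ in $\DD(\sqrt m/100)$ there is a Borel function $\Phi$ with values in $[0,1]$, depending only on $\cE$, $N$ and $m$, such that
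\[
\P(\xi_{z,a_*}\in\cE)=\big(1+O(N^{-1})\big)\,\E\,\Phi(\wT)+O\big(\ee^{-\sqrt m/C}\big).
\]
\end{proposition}

The last proposition supplies the inputs for i.i.d. matrices.

\begin{proposition}\label{prop:inputs}
Let $\kappa_0$ be sufficiently small in terms of $\kappa$.
\begin{enumerate}
\item[(i)] Under Assumption~\ref{ass}(a), write $X=A+\sqrt t\,G$ with $A$ independent of $G$. For each $|z|\le1-\delta$, with probability $1-O(\exp(-N^{1/11}))$, equation \eqref{eq:eta} has a solution and \eqref{eq:hyp} holds with $a_*=1$.
\item[(ii)] Under Assumption~\ref{ass}(b), there are $c>0$ and a matrix $X'$ satisfying Assumption~\ref{ass}(a), with a possibly larger $C_0$, such that uniformly over Borel sets $\mathcal F$,
\[
\P(X\in\mathcal F)=\big(1+O(N^{-1})\big)\,\P(X'\in\mathcal F)+O\big(\ee^{-N^c}\big).
\]
\end{enumerate}
\end{proposition}

\subsection{Proof of Theorems~\ref{thm:def} and~\ref{thm:iid}}
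Propositions~\ref{prop:llt} and~\ref{prop:rec} give
\[
\P(\xi_{z,a_*}\in\cE)=\big(1+O(N^{-1/7})\big)\,\E\,\Phi(\sT)+O\big(\ee^{-\sqrt m/C}\big).
\]
The Ginibre matrix is the special case $A=0$, $z=0$, $t=1$, in which $\eta=a=1$. Hence $\P(\xi^{\mathrm{Gin}}\in\cE)$ satisfies the same identity with the same $\Phi$. This proves Theorem~\ref{thm:def} for any $c<\min\{\kappa/2,1/7\}$.

Under Assumption~\ref{ass}(a), we condition on $A$ and apply Theorem~\ref{thm:def} on the event of Proposition~\ref{prop:inputs}(i). This proves Theorem~\ref{thm:iid} in case (a). Case (b) then follows from Proposition~\ref{prop:inputs}(ii). \qed

\subsection{Proof of Corollary~\ref{cor:JLM}}
By Kostlan's theorem \cite{Kostlan}, the set of squared moduli of the points of $\xi^{\mathrm{Gin}}$ has the law of $\{\gamma_1,\dots,\gamma_N\}$. For $R\le N^c$, the Ginibre count in $\DD(R)$ can therefore be coupled to equal $\cK_R$ outside an event of probability $\ee^{-N}$. It remains to check that the additive error in \eqref{eq:main} is negligible.

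For $R\ge1$ we have $\P(\gamma_k<R^2)\ge(\ee\,k!)^{-1}$ and $\P(\gamma_k\ge R^2)\ge\ee^{-R^2}$. Also, $\prod_{k>4R^2}\P(\gamma_k\ge R^2)$ is bounded away from zero. Consequently,
\[
\P(\cK_R=n)\ge\prod_{k\le n}\P(\gamma_k<R^2)\prod_{k>n}\P(\gamma_k\ge R^2)\ge\exp\big(-Cn^2\log(n+2)-CR^4\big).
\]
In the range of (i) this exceeds $\exp(-N^{9c/10})$, which proves (i).

The logarithmic asymptotics in (ii) and (iii) are known for $\cK_R$, which is a sum of independent Bernoulli variables; see \cite{JLM,Shirai,FL}. In the range of (iii) the probabilities for $\cK_R$ are at least $\exp(-N^{c/2})$, so they transfer to $\cN_R$. \qed

\subsection*{Outline of the paper}
Section~\ref{sec:density} computes the density of the Arnoldi matrix. Sections~\ref{sec:llt} and~\ref{sec:zeros} prove Propositions~\ref{prop:llt} and~\ref{prop:rec}. Appendix~\ref{app} proves Proposition~\ref{prop:inputs}.

\section{The density of the Arnoldi matrix}\label{sec:density}

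A \emph{frame} is a tuple $v=(v_0,\dots,v_m)$ of unit vectors such that $v_1,\dots,v_m$ are orthonormal and $v_0,\dots,v_{m-1}$ are linearly independent. Put $V_j:=(v_1,\dots,v_j)$ and $V:=V_m$. Let $\dif v$ be the following probability measure on frames. The vector $v_0$ is uniform, and each $v_j$ with $j\ge1$ is uniform on the unit sphere orthogonal to $V_{j-1}$.

Write the Gram--Schmidt decomposition
\[
(v_0,\dots,v_{m-1})=WS,\qquad W=(w_1,\dots,w_m),
\]
where $W$ has orthonormal columns and $S$ is upper triangular with positive diagonal. Let $V_\perp$ and $W_\perp$ complete $V$ and $W$ to unitary matrices. For a fixed frame, define
\begin{equation}\label{eq:D}
D(v):=\E\,\big|\det(W_\perp^*YV_\perp)\big|^{2m}.
\end{equation}
Finally, put $T':=ST$ and
\begin{equation}\label{eq:b}
b_j:=\sum_{i\le j}T_{ij}v_{i-1}=\sum_{i\le j}T'_{ij}w_i.
\end{equation}
For fixed $T$, and also for fixed $T'$, the vector $b_j$ depends only on $v_0,\dots,v_{j-1}$. Moreover, $\sum_j|b_j|^2=\|T'\|_2^2$.

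\begin{lemma}\label{lem:density}
There is a normalizing constant $Z$ such that the density of $(v,T)$ with respect to $\dif v\,\dif T$ is
\begin{equation}\label{eq:densT}
Z^{-1}(\det S)^{2m}D(v)\prod_{j=1}^mT_{jj}^{2j-1}\,\ee^{-\lambda|Bv_j-b_j|^2}.
\end{equation}
The density of $(v,T')$ with respect to $\dif v\,\dif T'$ is
\begin{equation}\label{eq:densT'}
Z^{-1}D(v)\prod_{j=1}^m(T'_{jj})^{2j-1}\,\ee^{-\lambda|Bv_j-b_j|^2}.
\end{equation}
\end{lemma}

\begin{proof}
Fix $v_0$. The matrix $U=(u_1,\dots,u_m)$ is the unique zero of the Gaussian field
\[
U\longmapsto YU-(v_0,u_1,\dots,u_{m-1})
\]
on the $N\times m$ matrices of full rank. The derivative of this field is block triangular, with $m$ diagonal blocks equal to $Y$. Its real Jacobian is therefore $|\det Y|^{2m}$. By the Kac--Rice formula \cite[Theorem 6.2]{AW}, the density of the zero at $U$ is the product of two factors. The first is the density of $YU$ at $(v_0,u_1,\dots,u_{m-1})$. The second is the conditional expectation of $|\det Y|^{2m}$ given this value of $YU$.

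Write $U=V\Gamma$, with $\Gamma$ upper triangular with positive diagonal. The conditioning says that $YV=WT'$. Up to a constant, the first factor is
\[
\prod_j\Gamma_{jj}^{-2N}\,\ee^{-\lambda|Bv_j-b_j|^2}.
\]
The matrix $YV_\perp$ is independent of $YV$. Under the conditioning,
\[
|\det Y|=\det T'\cdot|\det(W_\perp^*YV_\perp)|.
\]
Hence the second factor is $(\det S)^{2m}D(v)\prod_jT_{jj}^{2m}$. Also, Lebesgue measure $\dif U$ is a constant times $\prod_j\Gamma_{jj}^{2(N-j)+1}\,\dif\Gamma\,\dif V$.

We now pass from $\Gamma$ to $T$. They are related by $T\Gamma=\mathrm{diag}(1,\Gamma_{[m-1]})$, where the subscript $[k]$ denotes the upper left $k\times k$ block. With $\Gamma_{00}:=1$, the diagonal entries give $T_{jj}\Gamma_{jj}=\Gamma_{j-1,j-1}$. Thus $\Gamma_{jj}^{-1}=T_{11}\cdots T_{jj}$.

Fix the first $j-1$ columns and $T_{jj}$. The entries of $\Gamma$ above the diagonal in column $j$ are then an affine function of the corresponding entries of $T$, with linear part $-\Gamma_{jj}T_{[j-1]}^{-1}$. Therefore
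\[
\dif\Gamma=\prod_j\Gamma_{jj}^{2(j-1)}\,\Gamma_{j-1,j-1}^2\,\frac{\Gamma_{jj}}{T_{jj}}\ \dif T.
\]
Collecting the powers of the diagonal entries gives
\[
\prod_{j\le m}T_{jj}^{2m-1}\prod_{j<m}\Gamma_{jj}^2=\prod_{j\le m}T_{jj}^{2j-1}.
\]
This proves \eqref{eq:densT}.

For a fixed frame we have $T'_{jj}=S_{jj}T_{jj}$ and $\dif T'=\prod_jS_{jj}^{2(m-j)+1}\dif T$. Hence
\[
\prod_j(T'_{jj})^{2j-1}\dif T'=(\det S)^{2m}\prod_jT_{jj}^{2j-1}\dif T,
\]
which gives \eqref{eq:densT'}.
\end{proof}

\section{The local limit theorem: Proof of Proposition~\ref{prop:llt}}\label{sec:llt}

We integrate out the frame one vector at a time. We then show that $D(v)$ is essentially constant on the frames that contribute.

\subsection{One spherical integral}
Let $1\le j\le m$ and $b\in\C^N$, and let $V_{j-1}$ have orthonormal columns. Define
\[
I(V_{j-1},b):=\int\ee^{-\lambda|Bv-b|^2}\,\dif v,
\]
where $\dif v$ is the uniform probability measure on the unit sphere orthogonal to $V_{j-1}$. Let $\nu=\nu_{V_{j-1},b}$ be the probability measure on this sphere with density $\ee^{-\lambda|Bv-b|^2}/I(V_{j-1},b)$. Put
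\begin{equation}\label{eq:Q}
\cQ(b):=\eta^2\,b^*\wH b+\big|(V_{j-1}^*HV_{j-1})^{-1/2}V_{j-1}^*HB^*b\big|^2.
\end{equation}
For $j=1$ the second term is absent, and empty determinants equal one.

\begin{lemma}\label{lem:sphere}
There are numbers $\omega_j>0$, depending only on $j,B,t,N$, such that
\begin{equation}\label{eq:I}
I(V_{j-1},b)=\omega_j\,\frac{\ee^{-\lambda\cQ(b)}}{\det(V_{j-1}^*HV_{j-1})}\,\theta,\qquad 0<\theta\le m^C.
\end{equation}
If $|b|\le N^{-9/20}$, then $\theta=1+O(m^CN^{-1/3})$. In this case, for every matrix $K$ with $\|K\|\le1$ and every vector $w$ with $|w|\le1$,
\begin{equation}\label{eq:conc}
\nu\big(|v^*Kv-t\av{HK}|>N^{-1/4}\big)+\nu\big(|w^*v|>N^{-1/4}\big)\le\exp(-N^{2/5}).
\end{equation}
\end{lemma}

\begin{proof}
Compress $H^{-1}$ to the orthogonal complement of $V_{j-1}$. The inverse of this compression is
\[
H_\circ:=H-HV_{j-1}(V_{j-1}^*HV_{j-1})^{-1}V_{j-1}^*H.
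\]
On that complement its eigenvalues $h_i$ lie in $[m^{-C},m^C]$, and their product is $\det H/\det(V_{j-1}^*HV_{j-1})$. Put $\mu:=H_\circ B^*b$. We complete the square and use $1-BHB^*=\eta^2\wH$. For $v$ on the sphere this gives
\[
|Bv-b|^2=(v-\mu)^*H_\circ^{-1}(v-\mu)+\cQ(b)-\eta^2.
\]

Let $g$ be the complex Gaussian vector in the complement with mean $\mu$ and covariance $H_\circ/\lambda$. Let $f$ be the density of $|g|^2$. Then $\nu$ is the law of $g$ conditioned on $|g|^2=1$. Moreover, \eqref{eq:I} holds with
\[
\theta=\sqrt{2\pi}\,\varsigma\,f(1),\qquad \varsigma^2:=t^2\av{H^2}/N.
\]

Write $\mu_i$ for the coordinates of $\mu$ in an eigenbasis of $H_\circ$. The characteristic function of $|g|^2$ is
\[
\phi(s)=\prod_i\frac{1}{1-\ii sh_i/\lambda}\exp\Big(\frac{\ii s|\mu_i|^2}{1-\ii sh_i/\lambda}\Big).
\]
For every $\mu$ it satisfies
\begin{equation}\label{eq:phi}
|\phi(s)|\le\big(1+s^2m^{-C}N^{-2}\big)^{-N/4}.
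\end{equation}
Fourier inversion gives $\sup f\le m^C\sqrt N$, and hence $\theta\le m^C$.

Now let $|b|\le N^{-9/20}$, so that $|\mu|^2\le m^CN^{-9/10}$. The matrix $H-H_\circ$ has rank less than $m$ and norm at most $m^C$. By \eqref{eq:eta},
\[
\sum_i\frac{h_i}{\lambda}=1+O\Big(\frac{m^C}{N}\Big),\qquad \sum_i\frac{h_i^2}{\lambda^2}=\varsigma^2+O\Big(\frac{m^C}{N^2}\Big).
\]
For $|s|\le N^{11/20}$, a Taylor expansion therefore gives
\[
\log\phi(s)=\ii s-\tfrac12\varsigma^2s^2+O(m^CN^{-7/20}).
\]
By \eqref{eq:phi}, the integral of $|\phi|$ over the remaining $s$ is super-polynomially small. Fourier inversion now yields $\theta=1+O(m^CN^{-1/3})$.

To prove \eqref{eq:conc}, we may treat the Hermitian and anti-Hermitian parts of $K$ separately, and likewise the real and imaginary parts of $w^*v$. So let $K=K^*$, and put $F(v):=v^*Kv+\mathrm{Re}\,w^*v$. For real $s$ with $|s|\le N^{3/4}$,
\[
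\int\ee^{sF}\,\dif\nu=\E\big[\ee^{sF(g)}\big]\,\frac{f_s(1)}{f(1)},
\]
where $f_s$ is the density of $|g|^2$ under the law of $g$ tilted by $\ee^{sF(g)}$.

The tilted law is Gaussian. Its covariance is within a factor $2$ of $H_\circ/\lambda$, and its mean has norm at most $m^CN^{-1/4}$. Hence \eqref{eq:phi} applies to it, and $f_s(1)/f(1)\le m^C$. The variance of $F(g)$ under each tilted law is at most $m^C/N$. Also, $\E F(g)=t\av{HK}+O(m^CN^{-9/20})$. Therefore
\[
\int\ee^{s(F-t\av{HK})}\,\dif\nu\le m^C\exp\big(m^C|s|N^{-9/20}+m^Cs^2/N\big).
\]
Markov's inequality with $s=\pm N^{3/4}m^{-C'}$, for a sufficiently large absolute constant $C'$, proves \eqref{eq:conc}.
\end{proof}

We call a frame \emph{generic} if, for all $0\le i,j\le m$ and all $K\in\{1,H,\wH,BH\}$,
\begin{equation}\label{eq:generic}
\big|v_i^*Kv_j-\delta_{ij}\beta_i(K)\big|\le N^{-1/4}\|K\|,\qquad
\beta_i(K):=\begin{cases}\av{K},&i=0,\\ t\av{HK},&i\ge1.\end{cases}
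\end{equation}
For a generic frame, the Gram matrix of $v_0,\dots,v_{m-1}$ is close to the identity. Hence
\begin{equation}\label{eq:S}
\|S-1\|\le m^CN^{-1/4}.
\end{equation}
For every frame, $\det S\le1$ by Hadamard's inequality.

\subsection{The determinant}

\begin{lemma}\label{lem:D}
There is $D_0>0$, depending only on $B,t,N$, such that $D(v)\le N^{Cm^2}D_0$ for every frame, and
\[
D(v)=\big(1+O(m^CN^{-1/4})\big)D_0
\]
for every generic frame.
\end{lemma}

\begin{proof}
Put $B':=W_\perp^*BV_\perp$. The matrix in \eqref{eq:D} is $B'$ plus a matrix of independent complex Gaussians with variance $1/\lambda$. We use the duality formula for such matrices \cite{Grela,MO}:
\[
D(v)=\E\prod_{k=1}^m\det(B'^*B'+q_k).
\]
Here $q_1,\dots,q_m$ are the eigenvalues of $Q^*Q$, and $Q$ is an $m\times m$ matrix of independent centered complex Gaussians with variance $1/\lambda$. The Wishart density of the $q_k$ gives
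\begin{equation}\label{eq:dual}
D(v)=c_{m,\lambda}\int_{(0,\infty)^m}\prod_{k<l}(q_k-q_l)^2\prod_k\ee^{-\lambda q_k}\det(B'^*B'+q_k)\,\dif q.
\end{equation}

Let $H_q$ and $\wH_q$ be defined as in \eqref{eq:eta}, with $q$ in place of $\eta^2$. Then
\[
\begin{pmatrix}\sqrt q&-B\\ B^*&\sqrt q\end{pmatrix}^{-1}=\begin{pmatrix}\sqrt q\,\wH_q&BH_q\\ -H_qB^*&\sqrt q\,H_q\end{pmatrix},
\]
and this inverse has norm at most $q^{-1/2}$. Jacobi's identity for complementary minors gives
\begin{equation}\label{eq:jacobi}
\det(B'^*B'+q)=\det(B^*B+q)\det\cM(q),
\end{equation}
where
\[
\cM(q):=\begin{pmatrix}\sqrt q\,W^*\wH_qW&W^*BH_qV\\ -V^*H_qB^*W&\sqrt q\,V^*H_qV\end{pmatrix}.
\]
In particular, $0<\det\cM(q)\le q^{-m}$.

Put $J:=[\eta^2-N^{-1/4},\eta^2+N^{-1/4}]$. By \eqref{eq:generic} and \eqref{eq:S}, for a generic frame and $q\in J$ the matrix $\cM(q)$ is within $m^CN^{-1/4}$ of a matrix $\cM_0$ that does not depend on the frame. We obtain $\cM_0$ by setting $q=\eta^2$ and $w_i=v_{i-1}$, and replacing each inner product by its value in \eqref{eq:generic}. The Hermitian part of $\cM_0$ is block diagonal and is at least $m^{-C}$. Thus $\|\cM_0^{-1}\|\le m^C$. With $d_0:=\det\cM_0$, we get
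\begin{equation}\label{eq:d0}
m^{-Cm}\le d_0\le m^{Cm},\qquad \det\cM(q)=\big(1+O(m^CN^{-1/4})\big)d_0.
\end{equation}

Next, put $F(q):=\ee^{-\lambda q}\det(B^*B+q)$. The function $\log F$ is concave, and by \eqref{eq:eta} it is maximal at $\eta^2$. On $[\eta^2/2,2]$ we have $m^{-C}N\le-(\log F)''\le m^CN$. Hence $F(q)\ge F(\eta^2)/2$ for $|q-\eta^2|\le1/N$, and
\begin{equation}\label{eq:F}
F(q)\le F(\eta^2)\exp\big(-m^{-C}N^{3/4}|q-\eta^2|\big)\qquad\text{for }|q-\eta^2|\ge\tfrac12N^{-1/4}.
\end{equation}
Define
\[
D_0:=c_{m,\lambda}\,d_0^m\int_{J^m}\prod_{k<l}(q_k-q_l)^2\prod_kF(q_k)\,\dif q.
\]
Restrict each $q_k$ to the interval $\eta^2+[2k,2k+1]/(3mN)$. This shows that
\[
D_0\ge c_{m,\lambda}F(\eta^2)^mN^{-Cm^2}.
\]

For an arbitrary frame and every $q>0$, monotonicity in $q$ and \eqref{eq:jacobi} give
\[
\ee^{-\lambda q}\det(B'^*B'+q)\le\ee^{-\lambda q}\det(B'^*B'+q+N^{-1})\le N^{Cm}F(q+N^{-1}).
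\]
The squared Vandermonde determinant is at most $\prod_k(1+q_k)^{2m}$. By \eqref{eq:F}, the expression \eqref{eq:dual} is therefore at most $N^{Cm^2}D_0$. For the same reason, the part of it coming from the complement of $J^m$ is at most $N^{Cm^2}\exp(-m^{-C}N^{1/2})D_0$. For a generic frame, the part coming from $J^m$ is $(1+O(m^CN^{-1/4}))D_0$ by \eqref{eq:jacobi} and \eqref{eq:d0}.
\end{proof}

\subsection{Conclusion of the proof}
Fix either $T$ or $T'$. Construct a random frame by taking $v_0$ uniform and then drawing $v_j$ from $\nu_{V_{j-1},b_j}$ for $j=1,\dots,m$. This is possible because $b_j$ depends only on the earlier vectors. Denote the expectation for this construction by $\E_*$, and put $I_j:=I(V_{j-1},b_j)$. For every nonnegative function $\Psi$ of the frame,
\begin{equation}\label{eq:chain}
\int\Psi(v)\prod_j\ee^{-\lambda|Bv_j-b_j|^2}\,\dif v=\E_*\Big[\Psi(v)\prod_jI_j\Big].
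\end{equation}

Suppose that the fixed matrix is so small that $|b_j|\le N^{-9/20}$ for all $j$ and all frames. Then
\begin{equation}\label{eq:nongen}
\P_*(v\text{ is not generic})\le\exp(-N^{1/3}).
\end{equation}
Indeed, the conditions \eqref{eq:generic} with $i=j=0$ follow from concentration on the sphere. The others follow from \eqref{eq:conc}, applied at step $j$ with the vectors $Kv_i/\|K\|$ and $K^*v_i/\|K\|$ for $i<j$.

Put
\[
Z_0:=D_0\prod_{j=1}^m\omega_j\,\big(t\av{H^2}\big)^{1-j}.
\]
We have $\cQ(b)\ge m^{-C}|b|^2$. Hence Lemmas~\ref{lem:sphere} and~\ref{lem:D} imply, for every frame and with no smallness assumption, that
\begin{equation}\label{eq:crude}
D(v)\prod_jI_j\le Z_0\,N^{Cm^2}\exp\big(-m^{-C}N\|T'\|_2^2\big).
\end{equation}

\medskip\noindent\underline{Step 1: bounded matrices.}
Fix an absolute constant $L\ge2$, and suppose that $\|\wT\|_2\le m^L$. The constants in the error terms of this step may depend on $L$. For small $\kappa$, the bound \eqref{eq:nongen} applies.

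Consider a generic frame. We have $V_{j-1}^*HV_{j-1}=t\av{H^2}+O(m^CN^{-1/4})$. Insert $b_j=\sum_iT_{ij}v_{i-1}$ into \eqref{eq:Q}, and use \eqref{eq:generic} together with $\av{\wH}=1/t$. This gives
\[
\cQ(b_j)=\frac{\eta^2}{t}|T_{1j}|^2+t\Big(\eta^2\av{H\wH}+\frac{|\av{BH^2}|^2}{\av{H^2}}\Big)\sum_{i=2}^j|T_{ij}|^2+O(m^CN^{-5/4}).
\]
The bracket is exactly $a$. By \eqref{eq:That} and $|a_*-a|\le N^{-1/6}$,
\[
\lambda\sum_j\cQ(b_j)=\|\wT\|_2^2+O(m^CN^{-1/6}).
\]
Lemmas~\ref{lem:sphere} and~\ref{lem:D} and the bound \eqref{eq:S} now yield
\[
(\det S)^{2m}D(v)\prod_jI_j=\big(1+O(m^CN^{-1/6})\big)Z_0\,\ee^{-\|\wT\|_2^2}.
\]

By \eqref{eq:nongen} and \eqref{eq:crude}, the non-generic frames contribute at most $Z_0N^{Cm^2}\exp(-N^{1/3})$ to \eqref{eq:chain}. This is negligible compared with $Z_0\exp(-m^{2L})$. It follows from \eqref{eq:densT} that, on the set $\{\|\wT\|_2\le m^L\}$,
\begin{equation}\label{eq:ratio}
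\frac{\text{density of }\wT}{\text{density of }\sT}=\big(1+O(m^CN^{-1/6})\big)\,\Theta,
\end{equation}
where
\[
\Theta:=\frac{Z_0}{Z}\int\prod_jT_{jj}^{2j-1}\,\ee^{-\|\wT\|_2^2}\,\dif T.
\]

The variable $\|\sT\|_2^2$ has the law of $\gamma_{m^2}$. Hence $\P(\|\sT\|_2>m^2)\le\ee^{-m}$. Integrating \eqref{eq:ratio} with $L=2$ shows that $\Theta\le2$. The integral defining $\Theta$ is at least $N^{-Cm^2}$. Therefore
\begin{equation}\label{eq:Z}
Z_0/Z\le N^{Cm^2}.
\end{equation}

\medskip\noindent\underline{Step 2: the tail.}
We now use the density \eqref{eq:densT'}. By \eqref{eq:chain}, \eqref{eq:crude} and \eqref{eq:Z}, the density of $T'$ is at most
\[
N^{Cm^2}\prod_j(T'_{jj})^{2j-1}\exp\big(-m^{-C}N\|T'\|_2^2\big).
\]
Hence, for a sufficiently large absolute constant $L'$,
\[
\P\big(N\|T'\|_2^2>m^{L'}\big)\le N^{Cm^2}\exp(-m^{L'-C})\le\tfrac12\ee^{-m}.
\]
If $N\|T'\|_2^2\le m^{L'}$, then \eqref{eq:nongen} applies. The same computation gives
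\[
\P\big(N\|T'\|_2^2\le m^{L'},\ v\text{ is not generic}\big)\le N^{Cm^2}\exp(-N^{1/3})\le\tfrac12\ee^{-m}.
\]
Outside these two events, $\|T\|_2\le2\|T'\|_2$ by \eqref{eq:S}. Thus there is an absolute constant $L\ge2$ with $\P(\|\wT\|_2>m^L)\le\ee^{-m}$.

Finally, integrate \eqref{eq:ratio} with this value of $L$. Both laws give mass at least $1-\ee^{-m}$ to the set $\{\|\cdot\|_2\le m^L\}$. Hence $\Theta=1+O(m^CN^{-1/6})$, and Proposition~\ref{prop:llt} follows. \qed

\section{Reconstruction of the eigenvalues: Proof of Proposition~\ref{prop:rec}}\label{sec:zeros}

Put $\wY:=\sqrt{Na_*}\,Y$. Its eigenvalues $\zeta_i$ are the points of $\xi_{z,a_*}$. Set
\[
k:=\lfloor\sqrt m/10\rfloor,\qquad \varepsilon:=\ee^{-k/10},\qquad h:=\sqrt\varepsilon.
\]
Divide the plane into square cells of side $h$. Let $\cW$ be a square made of cells, with
\[
\DD(\sqrt m/100)\subset\cW\subset\DD(\sqrt m/20).
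\]
We call an event \emph{negligible} if it has probability $O(\ee^{-\sqrt m/C})$.

We first show that $\wT$ determines which cells of $\cW$ contain an eigenvalue. We then show that the positions of the eigenvalues inside these cells are almost uniform.

\subsection{Small-ball estimates}
We need the following standard consequences of the Gaussian component; compare \cite{BGKS}.

\begin{lemma}\label{lem:small}
We have $\E\|(\wY-\zeta)^{-1}\|\le N^C$ for every $\zeta\in\C$. Moreover, the following two events are negligible:
\begin{enumerate}
\item[(i)] some eigenvalue $\zeta_i$ is within distance $\varepsilon$ of the boundary of a cell of $\cW$;
\item[(ii)] $|\zeta_i-\zeta_j|<\sqrt h$ for some $i\ne j$ with $\zeta_i\in\cW$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $s_1\le s_2$ be the two smallest singular values of $\wY-\zeta$. The entries of this matrix are independent Gaussians with variance at least $m^{-C}$.

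By Schur's complement formula, each entry of $(\wY-\zeta)^{-1}$ is the reciprocal of such a Gaussian plus an independent shift. Similarly, each $2\times2$ minor of the inverse is, up to sign, the reciprocal of the determinant of a $2\times2$ Gaussian matrix plus an independent shift. The modulus of this determinant is the length of the first column times the distance of the second column from the line spanned by the first. Its moment of order $-3/2$ is therefore at most $m^C$.

The numbers $1/s_1$ and $1/(s_1s_2)$ are bounded by the sum of the moduli of the entries and of the minors, respectively. Hence, for all $r>0$,
\[
\P(s_1\le r)\le N^Cr^2,\qquad \P(s_1s_2\le r)\le N^Cr^{3/2}.
\]
The first bound gives the claim on the expectation.

It also shows that a disk of radius $r$ contains an eigenvalue with probability at most $N^Cr^2$. The region in (i) is covered by $Cm/(h\varepsilon)$ disks of radius $\varepsilon$. Thus (i) has probability at most $N^C\varepsilon/h=N^Ch$.

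If two eigenvalues lie within distance $r$ of $\zeta$, then $s_1s_2\le r^2$ by Weyl's product inequality. This has probability at most $N^Cr^3$. Take $r=2\sqrt h$ and a union bound over $Cm/h$ points $\zeta$. Thus (ii) has probability at most $N^C\sqrt h$.
\end{proof}

\subsection{The Arnoldi polynomial}
Define polynomials $x_m(\zeta),\dots,x_1(\zeta)$ and $P(\zeta)$ by
\begin{equation}\label{eq:x}
x_m:=\zeta^{m-1},\qquad \zeta x_{i-1}:=\sum_{j\ge i}\wT_{ij}x_j\quad(2\le i\le m),\qquad P:=\sum_j\wT_{1j}x_j.
\end{equation}
By downward induction, $x_i$ is divisible by $\zeta^{i-1}$, so these are indeed polynomials. We have $x_1(0)=\wT_{22}\cdots\wT_{mm}\ne0$. Hence the vector $x(\zeta)=(x_1,\dots,x_m)$ never vanishes, and $P(0)\neq0$. Both $x$ and $P$ are functions of $\wT$ alone.

Put $\tau:=t\sqrt{a_*}/\eta\in[m^{-C},m^C]$. Equations \eqref{eq:arn}, \eqref{eq:That} and \eqref{eq:x} give
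\begin{equation}\label{eq:res}
(\wY-\zeta)\,Vx(\zeta)=\tau P(\zeta)\,v_0-\zeta^mv_m.
\end{equation}

\begin{lemma}\label{lem:zeros}
Outside a negligible event, a cell of $\cW$ contains an eigenvalue of $\wY$ if and only if it contains a zero of $P$.
\end{lemma}

\begin{proof}
We first show that, outside a negligible event,
\begin{equation}\label{eq:decay}
|\zeta|^m\le m\,\varepsilon^{10}\,|x(\zeta)|\qquad\text{for all }\zeta\in\cW.
\end{equation}
Consider the lower right $k\times k$ block of $\sT$. With probability $1-O(\ee^{-m/C})$, its diagonal entries are at least $\frac34\sqrt m$, and its off-diagonal part has Hilbert--Schmidt norm at most $\frac14\sqrt m$. By Proposition~\ref{prop:llt}, the same is true for $\wT$.

On this event, every lower right block of $\wT$ of size at most $k$ has least singular value at least $\sqrt m/2$. Write $x_{\ge i}:=(x_i,\dots,x_m)$. For $m-k<i\le m$ and $\zeta\in\cW$, the recursion \eqref{eq:x} gives
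\[
|x_{\ge i}|\le\frac{2|\zeta|}{\sqrt m}\,|x_{\ge i-1}|\le\ee^{-1}|x_{\ge i-1}|.
\]
Iterating $k$ times yields $|x_m|\le\ee^{-k}|x|$. This proves \eqref{eq:decay}.

Next, outside a negligible event,
\begin{equation}\label{eq:ints}
\int_{\DD(m)}\|(\wY-\zeta)^{-1}\|\,\dif^2\zeta\le\varepsilon^{-1},\qquad \int_{\DD(m)}\frac{|x(\zeta)|}{|P(\zeta)|}\,\dif^2\zeta\le\varepsilon^{-1}.
\end{equation}
The first bound follows from Lemma~\ref{lem:small} and Markov's inequality. By Proposition~\ref{prop:llt}, it suffices to check the second bound with $\sT$ in place of $\wT$. The vector $x$ does not depend on the first row of $\sT$. After multiplication by an independent uniform phase, that row is a standard complex Gaussian vector. Hence $|P(\zeta)|/|x(\zeta)|$ has the law of the modulus of a standard complex Gaussian, and its reciprocal has finite mean. Markov's inequality applies again.

Finally, the spectrum of $Y$ is almost surely simple, and $v_0$ is independent of $Y$. Outside an event of probability $N^2\varepsilon^2$, every unit left eigenvector $l$ of $Y$ satisfies
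\begin{equation}\label{eq:left}
|l^*v_0|\ge\varepsilon.
\end{equation}

Assume \eqref{eq:decay}--\eqref{eq:left}, and let $\zeta\in\cW$ be a zero of $P$. Suppose that there is no eigenvalue within distance $\varepsilon$ of $\zeta$. Then the norm of the resolvent is subharmonic on that disk, and \eqref{eq:ints} gives $\|(\wY-\zeta)^{-1}\|\le\varepsilon^{-3}$. But \eqref{eq:res} and \eqref{eq:decay} give $\|(\wY-\zeta)^{-1}\|\ge m^{-1}\varepsilon^{-10}$. This is a contradiction.

Conversely, let $\zeta\in\cW$ be an eigenvalue with unit left eigenvector $l$. Multiply \eqref{eq:res} by $l^*$, and use \eqref{eq:decay} and \eqref{eq:left}. We get $|P(\zeta)|\le m^C\varepsilon^9|x(\zeta)|$. Suppose that $P$ has no zero within distance $\varepsilon$ of $\zeta$. Then $|x|/|P|$ is subharmonic on that disk, and \eqref{eq:ints} gives $|x(\zeta)|\le\varepsilon^{-3}|P(\zeta)|$. This is again a contradiction.

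Thus every zero in $\cW$ is within $\varepsilon$ of an eigenvalue, and every eigenvalue in $\cW$ is within $\varepsilon$ of a zero. Outside the event of Lemma~\ref{lem:small}(i), the two points lie in the same cell.
\end{proof}

\subsection{Conclusion of the proof}
We use the Schur integration formula \cite[Section 6.3]{HKPV}. It allows us to realize $X$ as $U(\Lambda+\Upsilon)U^*$, where $U$ is unitary, $\Lambda=\mathrm{diag}(\sigma_1,\dots,\sigma_N)$, and $\Upsilon$ is strictly upper triangular. With respect to Haar and Lebesgue measure, the joint density of these variables is proportional to
\begin{equation}\label{eq:schur}
\prod_{i<j}|\sigma_i-\sigma_j|^2\,\exp\big(-\lambda\|U(\Lambda+\Upsilon)U^*-A\|_2^2\big).
\end{equation}

Condition on $U$ and $\Upsilon$, on each $\zeta_i$ that lies outside $\cW$, and on the cell of each $\zeta_i$ that lies in $\cW$. Call these data \emph{good} if some configuration compatible with them has the following two properties: $\|X-A\|_2\le N$, and $|\zeta_i-\zeta_j|\ge\sqrt h$ whenever $i\ne j$ and $\zeta_i\in\cW$. By Lemma~\ref{lem:small}(ii) and the Gaussian tail of $\|G\|_2$, the data are good outside a negligible event.

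For good data, each cell of $\cW$ contains at most one eigenvalue. Now move the eigenvalues within their cells. Each factor of the Vandermonde determinant changes by a factor $1+O(\sqrt h)$, and the exponent in \eqref{eq:schur} changes by $O(N^Ch)$. Hence the conditional law is uniform on the product of the occupied cells, up to a factor $1+O(N^C\sqrt h)$.

For a set $\mathcal O$ of cells of $\cW$, place one independent uniform point in each cell of $\mathcal O$. Let $\psi(\mathcal O)$ be the probability that the resulting configuration belongs to $\cE$. We have shown that
\[
\P(\xi_{z,a_*}\in\cE)=\big(1+O(N^{-1})\big)\,\E\,\psi\big(\{\text{cells containing an eigenvalue}\}\big)+O\big(\ee^{-\sqrt m/C}\big).
\]
Define $\Phi(\wT):=\psi(\{\text{cells containing a zero of }P\})$. Lemma~\ref{lem:zeros} completes the proof. \qed

\appendix

\section{Inputs for i.i.d. matrices: Proof of Proposition~\ref{prop:inputs}}\label{app}

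In this appendix, constants may depend on $\delta$ and on the constants in Assumption~\ref{ass}. In part (i) the exponent in $t^{-C}$ is absolute.

\subsection{Proof of part (i)}
We use the averaged local law; see \cite[Theorem 3.1]{CES21} and \cite[Proposition 4.1]{CEK}. Let $A'$ have i.i.d. entries $N^{-1/2}\chi_0$, where $\chi_0$ satisfies \eqref{eq:mom}. Let $|z'|\le1-\delta/2$ and $N^{-1}\le\eta'\le1$. Put $B'=A'-z'$ and $H'=(B'^*B'+\eta'^2)^{-1}$. Then, for any fixed $\epsilon,D>0$, with probability at least $1-N^{-D}$,
\begin{equation}\label{eq:ll}
\big|\eta'\av{H'}-\mu\big|+\Big|\av{B'H'}+\frac{z'\mu}{\eta'+\mu}\Big|\le\frac{N^\epsilon}{N\eta'}.
\end{equation}
Here $\mu$ is the unique positive solution of $\mu=(\eta'+\mu)/\big((\eta'+\mu)^2+|z'|^2\big)$.

Both traces in \eqref{eq:ll} are bounded by $1/\eta'$, so the estimate also holds for their expectations. Changing one column of $A'$ changes the resolvent of the Hermitization of $B'$ by a matrix of rank at most two. It therefore changes these traces by $O(1/(N\eta'))$. By McDiarmid's inequality, the left side of \eqref{eq:ll} is at most $CN^{-9/20}/\eta'$ with probability $1-O(\exp(-N^{1/11}))$. We also have $\|A'\|\le C$ with probability $1-O(\ee^{-N})$, since the entries are sub-Gaussian.

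Now $A=\sqrt s\,A'$ with $s=1-t$. Put $\eta_0:=t\sqrt{1-|z|^2}$, and take $z'=z/\sqrt s$ and $\eta'=\eta_0/\sqrt s$. Direct substitution shows that $\mu=\sqrt{s(1-|z|^2)}$ and $\mu/(\eta'+\mu)=s$. Thus, with $\eta_0$ in place of $\eta$ in the definition of $H$,
\[
t\av{H}=1+O(t^{-C}N^{-9/20}),\qquad \av{BH}=-z+O(t^{-C}N^{-9/20}).
\]
The derivative of $\av{H}$ with respect to $\eta^2$ is $-\av{H^2}$, which is bounded away from zero. Hence \eqref{eq:eta} has a solution $\eta(z)=(1+o(1))\eta_0$. The first bound in \eqref{eq:hyp} follows if $\kappa_0<\kappa$.

Let $g(z):=-\av{BH}$, evaluated at $\eta(z)$. The same estimates give
\begin{equation}\label{eq:g}
g(z)=z+O(t^{-C}N^{-9/20}).
\end{equation}
Put $\ell:=N^{-1/5}$. By the implicit function theorem, $\eta$ and $g$ are smooth within distance $2\ell$ of $z$, and their first two derivatives are $O(t^{-C})$ there. Differentiating \eqref{eq:eta} gives $\partial_z\eta^2=\av{H^2B^*}/\av{H^2}$. Therefore
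\[
\partial_zg=\av{H}-\av{BHB^*H}+\av{BH^2}\,\partial_z\eta^2=a.
\]
Apply \eqref{eq:g} at the three points $z$, $z+\ell$ and $z+\ii\ell$, and take difference quotients. This yields
\[
|a-1|\le Ct^{-C}\big(\ell+N^{-9/20}\ell^{-1}\big)\le N^{-1/6},
\]
provided that $\kappa_0$ is small. \qed

\subsection{Proof of part (ii)}
We use the reverse heat flow of \cite{EPRSY}, with a pointwise error estimate. Let $t=N^{-\kappa_0}$, and let $\mathcal P_s=\ee^{s\Delta/4}$ be convolution with the law of $\sqrt s\,g$. Put $n:=\lceil4/\kappa_0\rceil$ and
\[
q_s:=\sum_{j<n}\frac{(-s\Delta/4)^jp}{j!}.
\]
By Assumption~\ref{ass}(b), for $j\le n$ we have
\begin{equation}\label{eq:smooth}
|\Delta^jp(w)|\le C(1+|w|)^Cp(w),\qquad |\nabla\log p(w)|+|\log p(w)|\le C(1+|w|)^C.
\end{equation}
Integration by parts shows that $q_t$ has integral one, that $\int wq_t=\int w^2q_t=0$, and that $\int|w|^2q_t=1-t$.

Choose $\vartheta>0$ so small that $|q_t/p-1|\le1/2$ on $\DD(N^\vartheta)$. Outside this disk, the integral of $(1+|w|^2)|q_t|$ is $O(\exp(-N^\vartheta))$, by \eqref{eq:mom} and \eqref{eq:smooth}. Define
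\[
p_0:=q_t\mathbf 1_{\DD(N^\vartheta)}+r\mathbf 1_{\DD(1)}.
\]
Here $r$ is the real polynomial of degree at most two for which $p_0$ and $q_t$ have the same moments up to order two. Its coefficients are $O(\exp(-N^\vartheta))$. Hence $0\le p_0\le2p$ and $\|p_0-q_t\|_{L^1}\le C\exp(-N^\vartheta)$.

It follows that $p_0$ is the density of $\sqrt{1-t}\,\chi_0$, where $\chi_0$ satisfies \eqref{eq:mom} with a larger constant. The law with density $p':=\mathcal P_tp_0$ thus satisfies Assumption~\ref{ass}(a). Let $X'$ be the corresponding matrix.

Differentiating $\mathcal P_sq_s$ in $s$, all terms but the last cancel. This gives
\[
|\mathcal P_tq_t-p|\le t^n\sup_{s\le t}\mathcal P_s|\Delta^np|.
\]
Let $|w|\le N^{\vartheta'}$, where $\vartheta'>0$ is sufficiently small in terms of $\vartheta$, $\kappa_0$ and the constants in \eqref{eq:smooth}. Then $p(w)\ge\exp(-CN^{C\vartheta'})$, and $p(w+y)\le2p(w)$ for $|y|\le t^{1/4}$. For $|y|>t^{1/4}$, the kernel of $\mathcal P_s$ is at most $t^{-1}\exp(-t^{-1/2})$, uniformly in $s\le t$. Hence $\mathcal P_s|\Delta^np|(w)\le CN^{C\vartheta'}p(w)$, and
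\[
|p'(w)-p(w)|\le Ct^nN^{C\vartheta'}p(w)+Ct^{-1}\exp(-N^\vartheta)\le N^{-3}p(w).
\]

So the densities of $X$ and $X'$ have ratio $1+O(N^{-1})$ on the set of matrices whose entries all have modulus at most $N^{\vartheta'-1/2}$. Under both laws, the complement of this set has probability $O(\exp(-N^{\vartheta'}))$. \qed

\end{document}
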